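# Macroscopic Fluctuation Theory for Mass Transport with Unknown Steady States

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper considers conservative mass transport on a $d$-dimensional torus, where each site repeatedly divides its mass among nearby sites in random proportions. For a general splitting law the dynamics are irreversible and the steady state is not known. When $d\ge2$, the steady state typically has long-range correlations. We prove that the large deviations of the stationary density are nevertheless governed by the quasi-potential of macroscopic fluctuation theory, with an explicit renormalized mobility. The result holds in every dimension, for every nondegenerate splitting law, and for all profiles in a fixed smooth neighborhood of the flat profile. On this neighborhood, the rate function is the integral of a local free energy if and only if the mobility and diffusion matrices are proportional. In that case it is the gamma rate function predicted by the additivity hypothesis. An example shows that the theory can be false far from the flat profile.

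## 1. Introduction

This paper studies rare density fluctuations in random mass transport. The system has $L^d$ sites on a discrete torus and holds $L^d$ units of mass. At each step, every site draws an independent random probability vector $q$ and sends the fraction $q_a$ of its mass to the site at displacement $a$. With steps read as layers of a bead pack, this is the $q$-model of granular physics (Coppersmith et al. 1996). It also describes the density of many random walkers moving in a common space-time random environment. Section 2 gives the formal definition.

Macroscopic fluctuation theory (MFT) predicts that a density profile $f$ appears in steady state with probability about $\exp\{-L^dV(f)\}$. The *quasi-potential* $V(f)$ is the least cost of steering the hydrodynamic equation from the flat profile to $f$ (Bertini et al. 2015). A second prediction comes from the *additivity hypothesis*, which treats large regions as independent apart from mass conservation. For mass transport it leads to gamma distributions (Chatterjee et al. 2014, Das et al. 2016), and hence to a rate function of the form $-\alpha\int\log f$.

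A planar example shows that the two predictions can differ. Each site sends a random fraction $U_1$ of its mass one step east. It then sends an independent random fraction $U_2$ of both pieces one step north. Table 1 gives the cost of a density wave of small amplitude $a$. In the second row, the two waves take the same values on sets of the same area, yet one costs four times as much as the other. No integral of a local free energy behaves in this way.

| Law of $U_1$ | Law of $U_2$ | $f=1+a\cos2\pi y_1$ | $f=1+a\cos2\pi y_2$ |
|---|---|---|---|
| Uniform $[0,1]$ | Uniform $[0,1]$ | $0.546\,a^2$ | $0.546\,a^2$ |
| Uniform $[0,1]$ | Uniform $[\frac14,\frac34]$ | $0.631\,a^2$ | $2.523\,a^2$ |
| Uniform $[\frac14,\frac34]$ | Uniform $[\frac14,\frac34]$ | $2.813\,a^2$ | $2.813\,a^2$ |

*Table 1. Leading term of $V(f)$, computed in Section 3.1.*

The difficulty in proving either prediction is the lack of a reference measure. The standard derivations of MFT rely on an explicit family of invariant measures for the conservative dynamics. The $q$-model has product invariant measures only for special splitting laws (Coppersmith et al. 1996, Snoeijer and van Leeuwen 2002).

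Our main result is that MFT gives the exact rate function near the flat profile, and its proof uses no formula for the steady state. The neighborhood does not shrink with $L$. The result therefore concerns probabilities of order $e^{-cL^d}$ and identifies the full nonlinear functional $V$. We do not determine the rate function on all profiles. Section 3.2 shows that MFT itself cannot do so for every splitting law.

### 1.1. Related Literature

The rigorous theory of hydrodynamic large deviations goes back to Kipnis et al. (1989). Quastel et al. (1999) extended it to a non-gradient system. For boundary-driven exclusion, Derrida et al. (2002) found a nonlocal rate function, and Bodineau and Giacomin (2004) derived the static principle from the dynamical one. Farfán et al. (2019) treat a reaction-diffusion model whose steady state is not explicit. In all of these works, the fast conservative dynamics are reversible with respect to product measures.

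The closest model with an established MFT description is that of Kipnis et al. (1982), studied by Bertini et al. (2005). Its bulk dynamics also have product invariant measures. Heydecker (2026) shows that its dynamical large deviations have pathological features when $d\ge2$.

For general splitting laws, Claudin et al. (1998) and Snoeijer and van Leeuwen (2002) study two-point correlations. The gamma laws of Chatterjee et al. (2014) and Das et al. (2016) are derived by assuming additivity. Garrido et al. (1990) and Grinstein et al. (1990) predicted that anisotropic conservative dynamics generically have long-range correlations, signalled by a structure factor that depends on direction at small wave numbers. We know of no earlier proof of the quasi-potential formula for a system with this behavior.

Our proof borrows several tools. The duality between mass transport and averaging is classical (Liggett and Spitzer 1981). The dual process is the random average process of Ferrari and Fontes (1998), and second-moment calculations like Lemma 5 appear there and in Balázs et al. (2006). We treat exponential moments as control problems with an entropy cost, as in Dupuis and Ellis (1997). Comparison with one smooth solution is the idea behind the methods of Dafermos (1979) and Yau (1991). Here that comparison is made on the dual process, which obeys a maximum principle.

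### 1.2. Contributions

- Theorem 1 identifies the limiting log-moment generating function of the stationary density with the value of the MFT control problem, for all small smooth test functions.
- Theorem 2 gives matching upper and lower large deviation bounds at every profile near the flat one.
- Theorem 3 gives a necessary and sufficient condition for additivity near the flat profile. The condition is automatic when $d=1$ and fails generically when $d\ge2$.

Section 2 states these results, and Section 3 works out two examples. Section 4 introduces the dual process and the main estimate. Section 5 lists open questions. Proofs are in the appendices.

### 1.3. Notation

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $\mathbb Z_L^d=(\mathbb Z/L\mathbb Z)^d$. On a lattice, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to counting measure. For a real function $f$ on $\mathbb T^d$ with Fourier coefficients $\hat f(k)$, set
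$$\|f\|_*=\sum_{k\in\mathbb Z^d}(1+|k|)^4|\hat f(k)|.$$
For a matrix $G$, write $|u|_G^2=u^{\mathsf T}Gu$. Relative entropy is denoted by $\mathrm H(\cdot\mid\cdot)$. Constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on the splitting law and may change from line to line.

## 2. The Fluctuation Problem

Let $A\subset\mathbb Z^d$ be finite. Let $q=(q_a)_{a\in A}$ be a random probability vector with $p_a=\mathbb Eq_a>0$. We assume throughout that
$$A-A\ \text{ generates }\mathbb Z^d\qquad\text{and}\qquad\kappa:=1-\mathbb E\sum_aq_a^2>0 .$$
The second condition says that mass is split with positive probability. We always take $L$ large enough that the points of $A$ are distinct modulo $L$.

Given independent copies $q(n,x)$ of $q$, the masses evolve by
$$W_{n+1}(x)=\sum_{a\in A}q_a(n,x-a)\,W_n(x-a),\qquad x\in\mathbb Z_L^d,\tag{1}$$
on the set $\{W\ge0:\sum_xW(x)=L^d\}$. The following lemma is proved in Appendix C.1.

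**Lemma 1.** *The chain (1) has a unique stationary distribution $\nu_L$.*

Our object of study is the empirical measure $\pi_L=L^{-d}\sum_xW(x)\delta_{x/L}$ under $\nu_L$.

The transport coefficients are defined as follows. Put $m=\sum_ap_aa$ and
$$D=\sum_ap_a(a-m)(a-m)^{\mathsf T},\qquad \Xi=\operatorname{Cov}\Big(\sum_aq_aa\Big),\qquad\mathcal L=\tfrac12\nabla\cdot D\nabla .$$
The matrix $D$ is positive definite. With $\hat q(\theta)=\sum_aq_ae^{2\pi\mathrm i\theta\cdot a}$ and $\hat p=\mathbb E\hat q$, let
$$\vartheta=\int_{\mathbb T^d}\frac{1-\mathbb E|\hat q(\theta)|^2}{1-|\hat p(\theta)|^2}\,d\theta,\qquad\sigma=\frac{\Xi}{\vartheta},\qquad S(k)=\frac{|k|_\sigma^2}{|k|_D^2}\quad(k\ne0).\tag{2}$$
Parseval's identity gives $\vartheta\ge\kappa$, and Jensen's inequality gives $\vartheta\le1$.

### 2.1. Main Results

The quasi-potential of a probability density $f$ on $\mathbb T^d$ is the value of the control problem
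$$V(f)=\inf_{\varrho,u}\ \frac12\int_0^\infty\!\!\int_{\mathbb T^d}|u|_\sigma^2\,dy\,dt\tag{3a}$$
$$\text{subject to}\quad\partial_t\varrho+\mathcal L\varrho=\nabla\cdot(\varrho\,\sigma u),\tag{3b}$$
$$\varrho(0,\cdot)=f,\qquad\varrho(t,\cdot)\to1\ \text{ uniformly as }t\to\infty.\tag{3c}$$
Here $u$ is $C^1$, while $\varrho>0$ is $C^1$ in time and $C^2$ in space. The infimum of the empty set is $+\infty$.

The variable $t$ measures time into the past, in a frame moving with the mean flow. In forward time, (3b) is a heat equation with velocity field $\sigma u$. Writing $u=\varrho E$ turns (3a) into the usual MFT action for a field $E$ and mobility $\varrho^2\sigma$.

The three theorems below are proved in Appendix C.3, using the estimate of Section 4.

**Theorem 1.** *There is $\varepsilon_0>0$ such that, whenever $\|\varphi\|_*<\varepsilon_0$,*
$$\lim_{L\to\infty}\frac1{L^d}\log\mathbb E_{\nu_L}\exp\Big\{\sum_x\varphi(x/L)W(x)\Big\}=\sup_f\Big\{\int\varphi f-V(f)\Big\}.\tag{4}$$

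**Theorem 2.** *Assume that $\Xi$ is nonsingular, and let $\operatorname{dist}$ metrize weak convergence. There is $\varepsilon_1>0$ such that every probability density $f$ with $\|f-1\|_*<\varepsilon_1$ satisfies*
$$\lim_{\delta\downarrow0}\ \limsup_{L\to\infty}\Big|\frac1{L^d}\log\nu_L\big(\operatorname{dist}(\pi_L,f\,dy)<\delta\big)+V(f)\Big|=0.$$

**Theorem 3.** *In the setting of Theorem 2, with $\varepsilon_1$ small enough,*
$$V(f)=\frac12\sum_{k\ne0}\frac{|\hat f(k)|^2}{S(k)}+O(\|f-1\|_*^3).\tag{5}$$

*(a) If $D=\alpha\sigma$ for a scalar $\alpha$, then $V(f)=-\alpha\int\log f$ on this neighborhood.*

*(b) Otherwise, there is no function $F$ such that $V(f)=\int F(f(y))\,dy$ on a neighborhood of the flat profile.*

**Remark 1.** The law of $q$ may be discrete, and its coordinates may vanish. No symmetry or weak-disorder assumption is made.

**Remark 2.** The mobility involves $\sigma$ rather than $\Xi$. The factor $1/\vartheta$ arises because the mass is rough on the lattice scale, and the cheapest way to bias the splittings responds to that roughness.

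### 2.2. Solution of the Control Problem

The optimality conditions for the right side of (4) form the system
$$\partial_t\psi=\mathcal L\psi+\rho|\nabla\psi|_\sigma^2,\qquad\psi(0,\cdot)=\varphi,\tag{6a}$$
$$\partial_t\rho+\mathcal L\rho=\nabla\cdot(\rho^2\sigma\nabla\psi),\qquad\rho(\infty,\cdot)=1.\tag{6b}$$
The next two lemmas construct a solution and show that it is globally optimal. They are proved in Appendix B.

**Lemma 2.** *There is $\beta>0$ with the following property. If $\varepsilon=\|\varphi\|_*$ is small enough, then (6) has a classical solution with $|\psi|\le C\varepsilon$. The function $\rho-1$, and the derivatives $\partial_t^i\nabla^j$ of $\psi$ and $\rho$ with $1\le2i+j\le4$, are bounded by $C\varepsilon e^{-\beta t}$. The quantities*
$$f_\varphi=\rho(0,\cdot),\qquad\Lambda(\varphi)=\int\varphi f_\varphi-\frac12\int_0^\infty\!\!\int\rho^2|\nabla\psi|_\sigma^2\tag{7}$$
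*depend smoothly on $\varphi$ in the norm $\|\cdot\|_*$. Moreover, $\|f_\varphi-1-S\varphi\|_*\le C\varepsilon^2$, where $S$ is the Fourier multiplier in (2), with $S(0)=0$.*

**Lemma 3.** *For small $\|\varphi\|_*$, the supremum in (4) equals $\Lambda(\varphi)$ and is attained at $f_\varphi$.*

## 3. Two Examples

### 3.1. The Planar Model

In the example of Section 1, $A=\{0,1\}^2$ and $\mathbb EU_i=\frac12$. Put $s_i=4\operatorname{Var}U_i$ and $b_i=\cos^2\pi\theta_i$. Then $D=\frac14I$ and $\Xi=\frac14\operatorname{diag}(s_1,s_2)$, and
$$|\hat p|^2=b_1b_2,\qquad\mathbb E|\hat q|^2=\prod_{i=1}^2\big(s_i+(1-s_i)b_i\big).$$
Since $\int(1-b_1)/(1-b_1b_2)\,d\theta=\int_0^1|\sin\pi\theta_1|\,d\theta_1=2/\pi$, we obtain
$$\vartheta=(1-s_1)(1-s_2)+\frac2\pi(s_1+s_2-2s_1s_2),\qquad S(k)=\frac{s_1k_1^2+s_2k_2^2}{\vartheta|k|^2}.$$
By (5), a wave of amplitude $a$ in direction $i$ costs $\vartheta a^2/(4s_i)+O(|a|^3)$. Table 1 uses $s_i\in\{\frac13,\frac1{12}\}$.

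### 3.2. Breakdown Far from the Flat Profile

Take $d=1$ and $A=\{0,1\}$. Let $q$ equal $(1,0)$ or $(0,1)$ with probability $\delta/2$ each, and $(\frac12,\frac12)$ otherwise. Then $\vartheta=1-\delta$, and $D=\alpha\sigma$ with $\alpha=(1-\delta)/\delta$. We show that (4) is false for $\delta=10^{-3}$ and $\varphi(y)=\sqrt\alpha\cos2\pi y$.

Along any path satisfying (3b),
$$\frac d{dt}\int\log\varrho=\int\Big(\sigma u\cdot\nabla\log\varrho-\frac12|\nabla\log\varrho|_D^2\Big)\le\frac1{2\alpha}\int|u|_\sigma^2 .$$
Hence $V(f)\ge\alpha\int(f-1-\log f)$ for every probability density $f$. Maximizing pointwise, the right side of (4) is at most
$$-\alpha\int\log(1-\varphi/\alpha)\le\int(\varphi+\varphi^2/\alpha)=\tfrac12 .$$

Now suppose that all the mass lies in $\{-j,\dots,0\}$, with $1\le j\le L-1$. With probability $(\delta/2)^2$, site $-j$ moves all its mass to the right while site $0$ keeps all of its own. Repeating this $L-1$ times gives $\nu_L(W(0)=L)\ge(\delta/2)^{2L}$. The lower limit on the left side of (4) is therefore at least $\sqrt\alpha-2\log(2/\delta)>16$. This fluctuation uses two fronts of microscopic width, which (3) does not describe.

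## 4. The Dual Process

Define the averaging operators and their noise by
$$K_nf(x)=\sum_aq_a(n,x)f(x+a),\qquad Pf(x)=\sum_ap_af(x+a),\qquad\xi_{n,x}(f)=K_nf(x)-Pf(x).$$
Set $h_0(x)=\varphi(x/L)$ and $h_{n+1}=K_nh_n$. The sum $M_n=\sum_xh_n(x)$ is a bounded martingale. The proof of Lemma 1 shows that
$$\langle h_0,W\rangle\ \text{ under }\nu_L\ \text{ has the law of }\ M_\infty=\lim_nM_n.\tag{8}$$
Unlike the masses, the dual variables stay small: $\|h_n\|_\infty\le\|\varphi\|_\infty$ for every realization of the splittings.

We will use the quantities
$$\Gamma_x(f,g)=\mathbb E[\xi_{0,x}(f)\xi_{0,x}(g)],\qquad o_x(f)=\max_{a,b\in A}|f(x+a)-f(x+b)|,\qquad\mathcal D(f)=\sum_xo_x(f)^2,$$
and write $\Gamma_x(f)=\Gamma_x(f,f)$. Note that $|\xi_{n,x}(f)|\le o_x(f)$. Since $A-A$ generates $\mathbb Z^d$, each $z\in\mathbb Z^d$ has a constant $C_z$ such that
$$\sum_x\big(f(x+z)-f(x)\big)^2\le C_z\,\mathcal D(f).\tag{9}$$

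The first ingredient is a Lyapunov function for the dual process.

**Lemma 4.** *Let $U(f)=\|f\|_2^2+\kappa^{-1}\mathbb E\|K_0f\|_2^2$. Then $U(f)=\langle f,Bf\rangle$, where $B$ is a symmetric convolution operator of finite range, with nonnegative entries and row sums $1+\kappa^{-1}$. Moreover,*
$$\mathbb EU(K_0f)\le U(f)-c\,\mathcal D(f).$$

The second ingredient measures the roughness that a constant slope develops. It is the source of the factor $1/\vartheta$.

**Lemma 5.** *On $\mathbb Z^d$, let $f_0(x)=e\cdot x$ and $f_{j+1}=K_jf_j$. There are numbers $c_j\uparrow1/\vartheta$ and $v_\ell=o(\ell)$, independent of $e\in\mathbb R^d$, such that*
$$\mathbb E\Gamma_x(f_j)=c_j|e|_\Xi^2,\qquad\mathbb Eo_x(f_j)^2\le C|e|^2,\qquad\mathbb E\big(f_\ell(x)-P^\ell f_0(x)\big)^2\le Cv_\ell|e|^2.$$

These lemmas are proved in Appendices C.1 and C.2. The following estimate is the core of the paper, and Appendix A is devoted to it.

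**Theorem 4.** *If $\|\varphi\|_*$ is small enough, then $L^{-d}\log\mathbb Ee^{M_\infty}\to\Lambda(\varphi)$ as $L\to\infty$.*

The idea is as follows. From the solution of (6) we build an explicit biased law $\mathbb P^*$ for the splittings. Its reward minus its entropy cost is about $L^d\Lambda(\varphi)$. Any other law pays an additional entropy $H$ relative to $\mathbb P^*$. Because the dual process is bounded by $\varepsilon=\|\varphi\|_*$, this entropy can create at most $C\varepsilon H$ of additional gradient energy. The resulting gain is at most $C\sqrt\varepsilon\,H$, which does not cover the cost.

## 5. Conclusions

Near the flat profile, the steady-state large deviations of random mass transport depend on the splitting law only through $D$ and $\sigma$. They are given by MFT even when no local free energy exists. Three questions remain.

**Large amplitudes.** Section 3.2 shows that the full rate function must account for microscopic fronts. We know neither its form nor the amplitude at which it leaves $V$.

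**Rough test functions.** The multiplier $S$ is not bounded on $L^\infty$ in the anisotropic case. It is unclear whether (4) holds for a small multiple of the indicator of a box.

**Nonlinear transport.** The duality (8) requires the splitting proportions to be independent of the masses. Mass-dependent rules need another source for the maximum principle.

## Appendix A. Proof of Theorem 4

Let $\varepsilon=\|\varphi\|_*>0$ be small, and let $(\psi,\rho)$ be given by Lemma 2, so that $\frac12\le\rho\le2$.

Fix an integer $\ell$, take $L$ large depending on $\ell$, and let $N\ge L^3$ be a multiple of $\ell$. Constants $C_\ell$ and $O_\ell(\cdot)$ may depend on $\ell$ and $\varphi$, but not on $L$ or $N$. Plain constants do not depend on $\ell$, so the smallness required of $\varepsilon$ does not either. By Lemma 5,
$$\delta_\ell:=\Big|\frac1\ell\sum_{j<\ell}c_j-\frac1\vartheta\Big|+\frac{v_\ell}\ell\longrightarrow0\qquad(\ell\to\infty).$$

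### A.1. The Comparison Process and the Biased Law

Write each step $n<N$ as $n=i\ell+j$ with $0\le j<\ell$, and call $i$ its *block*. Let $\mathcal F_n$ be generated by the splittings before step $n$. The weights $\omega_i=e^{-\beta i\ell/L^2}$ satisfy
$$\sum_i\ell L^{-2}\omega_i\le C.\tag{10}$$

For a function $F(t,y)$, define $[F]_n(x)=F\big(n/L^2,(x+nm)/L\big)$. Put $r=\nabla\cdot(\rho^2\sigma\nabla\psi)$, and let $P^\dagger$ be the adjoint of $P$. Taylor's formula, (6) and Lemma 2 give
$$P^\dagger[\rho]_{n+1}-[\rho]_n=L^{-2}[r]_n+O(\omega_iL^{-3}),\tag{11}$$
$$b_i:=P^\ell[\psi]_{i\ell}-[\psi]_{(i+1)\ell}=-\ell L^{-2}\big[\rho|\nabla\psi|_\sigma^2\big]_{i\ell}+O_\ell(\omega_iL^{-3}).\tag{12}$$

The comparison process uses the same splittings as $h_n$, but restarts from $\psi$ in each block:
$$g_n=K_{n-1}\cdots K_{i\ell}[\psi]_{i\ell},\qquad w_n=h_n-g_n.$$
The product is empty when $n=i\ell$. We have $w_0=0$, $\|w_n\|_\infty\le C\varepsilon$ and $o_x(g_n)\le C_\ell\omega_i/L$. Set
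$$Z_i=K_{(i+1)\ell-1}\cdots K_{i\ell}-P^\ell,\qquad\eta_i=Z_i[\psi]_{i\ell}+b_i .$$
Then
$$w_{n+1}=K_nw_n+\eta_i\mathbf 1\{j=\ell-1\},\qquad Z_i[\psi]_{i\ell}=\sum_{j<\ell}P^{\ell-1-j}\xi_{i\ell+j,\cdot}(g_{i\ell+j}).\tag{13}$$

Let $\mathbb P$ be the original law of the first $N$ steps. Define $\mathbb P^*$ as follows. Given $\mathcal F_n$, the vectors $q(n,x)$ are independent, and their densities relative to the law of $q$ are
$$\exp\big\{[\rho]_{n+1}(x)\,\xi_{n,x}(g_n)-\lambda_{n,x}\big\}.$$
The normalizing constants satisfy
$$\lambda_{n,x}=\tfrac12[\rho]_{n+1}(x)^2\,\Gamma_x(g_n)+O_\ell(\omega_iL^{-3}).\tag{14}$$
Each site contributes at most $Co_x(g_n)^2$ to the relative entropy, so $\mathrm H(\mathbb P^*\mid\mathbb P)\le C_\ell L^d$.

From now on, $\mathbb Q$ is either $\mathbb P^*$ or the law with density $e^{M_N}/\mathbb Ee^{M_N}$ relative to $\mathbb P$. Since $|M_N|\le\varepsilon L^d$, in both cases
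$$\mathrm H(\mathbb Q\mid\mathbb P)\le C_\ell L^d.\tag{15}$$
Define
$$H=\mathrm H(\mathbb Q\mid\mathbb P^*),\qquad\mathcal E=\mathbb E_{\mathbb Q}\sum_{n<N}\mathcal D(w_n).$$
The symbol $\mathsf e$ denotes any quantity bounded in absolute value by $C_\ell L^{-1}(L^d+\mathcal E)$. By (9), (10) and Cauchy–Schwarz, for each fixed $z$,
$$\sum_{n,x}\omega_iL^{-3}=\mathsf e,\qquad\mathbb E_{\mathbb Q}\sum_{n,x}\omega_iL^{-2}\big(o_x(w_n)+|w_n(x+z)-w_n(x)|\big)=\mathsf e.\tag{16}$$

Order the pairs $(n,x)$ first by $n$ and then by $x$. Let $H_{n,x}$ be the relative entropy between the conditional laws of $q(n,x)$ under $\mathbb Q$ and $\mathbb P^*$, given all preceding splittings. The chain rule gives $\sum\mathbb E_{\mathbb Q}H_{n,x}=H$.

Let $f$ be $\mathcal F_n$-measurable. By Pinsker's inequality and an expansion of the density of $\mathbb P^*$, the conditional $\mathbb Q$-mean of $\xi_{n,x}(f)$ is
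$$[\rho]_{n+1}(x)\,\Gamma_x(g_n,f)+\Big(O\big(H_{n,x}^{1/2}\big)+O_\ell(\omega_iL^{-2})\Big)o_x(f).\tag{17}$$

### A.2. Averaging over a Block

Call a family $Y_{i,x}$ *local* if $|Y_{i,x}|\le C_\ell$ and $Y_{i,x}$ depends only on the splittings in block $i$ within distance $C_\ell$ of $x$. All estimates in this subsection also hold when the sums are restricted to an initial segment of the blocks.

**Lemma 6.** *If $Y$ is local and each $a_{i,x}$ is bounded and $\mathcal F_{i\ell}$-measurable, then*
$$\Big|\mathbb E_{\mathbb Q}\sum_{i,x}a_{i,x}(Y_{i,x}-\mathbb EY_{i,x})\Big|\le C_\ell L^{d/2}\Big(\mathbb E_{\mathbb Q}\sum_{i,x}a_{i,x}^2\Big)^{1/2}.$$

*Proof.* Partition the sites into at most $C_\ell$ classes, so that the variables $Y_{i,x}$ within a class depend on disjoint sets of splittings. Hölder's inequality and Hoeffding's lemma give, for real $s$,
$$\mathbb E\Big[\exp\Big\{s\sum_xa_{i,x}(Y_{i,x}-\mathbb EY_{i,x})-C_\ell s^2\sum_xa_{i,x}^2\Big\}\,\Big|\,\mathcal F_{i\ell}\Big]\le1.$$
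The product of these exponentials over $i$ has $\mathbb P$-mean at most one. By the entropy inequality, its logarithm has $\mathbb Q$-mean at most $\mathrm H(\mathbb Q\mid\mathbb P)$. Use (15) and optimize over $s$. ∎

Within distance $C_\ell$ of $x$, the function $[\psi]_{i\ell}$ is affine with slope $L^{-1}[\nabla\psi]_{i\ell}(x)$, up to $O_\ell(\omega_iL^{-2})$. Thus Lemma 5 applies to the $\mathbb P$-means of $\Gamma_x(g_n)$, $o_x(g_n)^2$ and $\eta_i(x)^2$, with errors $O_\ell(\omega_iL^{-3})$.

Each of these three quantities is $\omega_iL^{-2}$ times a local variable. For $\mathcal F_{i\ell}$-measurable coefficients with $|a_{n,x}|\le C$, Lemma 6 therefore gives
$$\mathbb E_{\mathbb Q}\sum_{n,x}a_{n,x}\Gamma_x(g_n)=L^{-2}\,\mathbb E_{\mathbb Q}\sum_{n,x}a_{n,x}\,c_j\big[|\nabla\psi|_\Xi^2\big]_{i\ell}(x)+\mathsf e,\tag{18}$$
$$\mathbb E_{\mathbb Q}\sum_{n,x}a_{n,x}^2\,o_x(g_n)^2\le C\varepsilon^2L^{-2}\,\mathbb E_{\mathbb Q}\sum_{n,x}\omega_ia_{n,x}^2+\mathsf e,\tag{19}$$
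$$\mathbb E_{\mathbb Q}\sum_i\|\eta_i\|_2^2\le C\delta_\ell L^d+\mathsf e.\tag{20}$$

The next lemma handles terms in which only one of the two factors is smooth.

**Lemma 7.** *Let*
$$\Phi_{i,x}(g,w)=\sum_{|z|,|z'|\le C_\ell}Y^{z,z'}_{i,x}\big(g(x+z)-g(x)\big)\big(w(x+z')-w(x)\big),$$
*where the coefficients are local and their means $\bar Y^{z,z'}$ do not depend on $i$, $x$ or $L$. Put $G=\sum\bar Y^{z,z'}z'z^{\mathsf T}$. For $F=1$ and for $F=\rho^2$,*
$$\mathbb E_{\mathbb Q}\sum_{i,x}[F]_{i\ell}(x)\,\Phi_{i,x}\big([\psi]_{i\ell},w_{i\ell}\big)=-L^{-2}\,\mathbb E_{\mathbb Q}\sum_i\big\langle[\nabla\cdot(FG\nabla\psi)]_{i\ell},w_{i\ell}\big\rangle+\mathsf e.$$

*Proof.* The factor multiplying $Y_{i,x}^{z,z'}$ is $\mathcal F_{i\ell}$-measurable and is bounded by $C_\ell L^{-1}|w_{i\ell}(x+z')-w_{i\ell}(x)|$. By Lemma 6 and (9), replacing $Y$ by $\bar Y$ costs at most $C_\ell L^{-1}(L^d\mathcal E)^{1/2}=\mathsf e$.

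Next replace the increment of $[\psi]_{i\ell}$ by $L^{-1}[z\cdot\nabla\psi]_{i\ell}(x)$. This costs $\mathsf e$ by (16). Finally, summation by parts gives, for any bounded $w$,
$$L^{-1}\sum_x[Fz\cdot\nabla\psi]_{i\ell}(x)\big(w(x+z')-w(x)\big)=-L^{-2}\big\langle[z'\cdot\nabla(Fz\cdot\nabla\psi)]_{i\ell},w\big\rangle+O_\ell(\omega_iL^{d-3})\|w\|_\infty .$$
Multiply by $\bar Y^{z,z'}$ and sum over $z$, $z'$ and $i$. ∎

The matrix $G$ is determined by linear functions, since $e'^{\mathsf T}Ge$ is the mean of $\Phi_{i,x}$ at $g(x)=e\cdot x$ and $w(x)=e'\cdot x$. We use two instances.

1. The form $\Gamma_x(K_{n-1}\cdots K_{i\ell}g,\ K_{n-1}\cdots K_{i\ell}w)$, with $j$ fixed. Here $G=c_j\Xi$, by Lemma 5 and polarization.
2. The form $(Z_ig)(x)\,(BZ_iw)(x)$. Here $\|G\|\le Cv_\ell$, by Lemma 5 and Cauchy–Schwarz.

Both forms vanish when either argument is constant, so both have the shape required in Lemma 7.

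### A.3. The Energy Estimate

**Lemma 8.** *For small $\varepsilon$ and large $L$,*
$$\mathcal E\le C\varepsilon H+C\delta_\ell L^d+C_\ell L^{d-1}.$$

*Proof.* Put $u_i=\mathbb E_{\mathbb Q}U(w_{i\ell})$ and $u^*=\max_{i\le N/\ell}u_i$. Fix $I\le N/\ell$. In this proof, sums over steps or blocks run over the first $I$ blocks.

*Step 1: averaging steps.* Pass from $Pw_n$ to $K_nw_n$ by adding the variables $\xi_x=\xi_{n,x}(w_n)$ one at a time. If $f$ is the function just before $\xi_x$ is added, then $U$ increases by
$$2(Bf)(x)\,\xi_x+B(0,0)\,\xi_x^2 .$$
This increment is bounded in absolute value by $C\bar w_xo_x(w_n)$, where $\bar w_x$ is the maximum of $|w_n|$ within a fixed distance of $x$.

If each $q(n,x)$ had the law of $q$, the conditional means of these increments would sum to $B(0,0)\sum_x\Gamma_x(w_n)$. Lemma 4 says that
$$U(Pw_n)+B(0,0)\sum_x\Gamma_x(w_n)\le U(w_n)-c\,\mathcal D(w_n).$$
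Under $\mathbb Q$, the conditional law of $q(n,x)$ differs from the law of $q$ by at most $C\big(H_{n,x}^{1/2}+o_x(g_n)\big)$ in total variation. Young's inequality and $\bar w_x\le C\varepsilon$ therefore give
$$\mathbb E_{\mathbb Q}\big[U(K_nw_n)-U(w_n)\big]\le\mathbb E_{\mathbb Q}\Big[-c\,\mathcal D(w_n)+C\varepsilon^2\sum_xH_{n,x}+C\sum_xo_x(g_n)^2\bar w_x^2\Big].\tag{21}$$

Each value of $w_n$ is an average of nearby values of $w_{i\ell}$, so
$$\bar w_x^2\le2w_{i\ell}(x)^2+2\sum_{|z|\le C_\ell}\big(w_{i\ell}(x+z)-w_{i\ell}(x)\big)^2.$$
Insert this in (21) and sum over $n$. By (19) and (10), the first term contributes at most $C\varepsilon^2u^*+\mathsf e$. The second contributes at most $C_\ell L^{-2}\mathcal E=\mathsf e$.

*Step 2: restarts.* By (13), the restart at the end of block $i$ increases $U$ by
$$U(\eta_i)+2\langle BZ_iw_{i\ell},Z_i[\psi]_{i\ell}\rangle+2\langle BZ_iw_{i\ell},b_i\rangle+2\langle BP^\ell w_{i\ell},\eta_i\rangle.\tag{22}$$
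We sum over $i$ and take $\mathbb Q$-means. The first term gives at most $C\delta_\ell L^d+\mathsf e$, by (20). The second obeys the same bound, by the second instance of Lemma 7 and (10). The third gives $\mathsf e$ by (12) and (16), because $Z_i$ annihilates constants.

For the last term, set
$$a_n=(P^\dagger)^{\ell-1-j}BP^\ell w_{i\ell}.$$
This function is $\mathcal F_{i\ell}$-measurable, with $\|a_n\|_\infty\le C\varepsilon$ and $\|a_n\|_2\le C\|w_{i\ell}\|_2$. By (13),
$$\langle BP^\ell w_{i\ell},\eta_i\rangle=\langle BP^\ell w_{i\ell},b_i\rangle+\sum_{j<\ell}\sum_xa_n(x)\,\xi_{n,x}(g_n).$$
Apply (17) with $f=g_n$. By (19), the resulting entropy error is at most
$$C\,\mathbb E_{\mathbb Q}\sum_{n,x}\big(\varepsilon H_{n,x}+\varepsilon^{-1}a_n(x)^2o_x(g_n)^2\big)\le C\varepsilon H+C\varepsilon u^*+\mathsf e.$$
Apply (18) to the main term of (17). Then move $(P^\dagger)^{\ell-1-j}$ onto the smooth factor, which changes each summand by $O_\ell(\omega_iL^{-3})$. Together with (12), this leaves
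$$L^{-2}\Big(\sum_{j<\ell}c_j-\frac\ell\vartheta\Big)\,\mathbb E_{\mathbb Q}\sum_i\big\langle BP^\ell w_{i\ell},\big[\rho|\nabla\psi|_\Xi^2\big]_{i\ell}\big\rangle+\mathsf e=O(\delta_\ell L^d)+\mathsf e.$$

*Step 3: conclusion.* Since $u_0=0$, Steps 1 and 2 give
$$u_I+c\,\mathbb E_{\mathbb Q}\sum_{n<I\ell}\mathcal D(w_n)\le C\varepsilon H+C\varepsilon u^*+C\delta_\ell L^d+\mathsf e.$$
Maximize over $I$. For small $\varepsilon$, the term $C\varepsilon u^*$ can be absorbed, so $u^*\le C\varepsilon H+C\delta_\ell L^d+\mathsf e$. Now take $I=N/\ell$. For large $L$, the part $C_\ell\mathcal E/L$ of $\mathsf e$ can also be absorbed. ∎

### A.4. Completion of the Proof

Write $\langle[\rho]_N,h_N\rangle$ as a telescoping sum, and use $h_n=g_n+w_n$ and the definition of $\mathbb P^*$. This gives the exact identity
$$\langle[\rho]_N,h_N\rangle-\log\frac{d\mathbb P^*}{d\mathbb P}=\langle[\rho]_0,h_0\rangle+X+R,\tag{23}$$
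where
$$X=\sum_{n<N}\Big(\langle P^\dagger[\rho]_{n+1}-[\rho]_n,g_n\rangle+\sum_x\lambda_{n,x}\Big),$$
$$R=\sum_{n<N}\Big(\langle P^\dagger[\rho]_{n+1}-[\rho]_n,w_n\rangle+\sum_x[\rho]_{n+1}(x)\,\xi_{n,x}(w_n)\Big).$$
Since $N\ge L^3$, we have $\langle[\rho]_N,h_N\rangle=M_N+O(L^{d-1})$. Also, $\langle[\rho]_0,h_0\rangle=L^d\int\varphi f_\varphi+O(L^{d-1})$.

For $X$, use (11), (14), (18) and $g_n=[\psi]_n+O_\ell(L^{-1})$. The resulting sums are Riemann sums of Lipschitz functions whose values and derivatives decay exponentially in time. Hence
$$\mathbb E_{\mathbb Q}X=L^d\int_0^\infty\!\!\int\Big(r\psi+\frac12\rho^2|\nabla\psi|_\sigma^2\Big)+O(\delta_\ell L^d)+\mathsf e.\tag{24}$$
Integration by parts gives $\int r\psi=-\int\rho^2|\nabla\psi|_\sigma^2$.

For $R$, use (11), (16) and (17). By Cauchy–Schwarz,
$$\mathbb E_{\mathbb Q}R=\mathbb E_{\mathbb Q}\sum_n\Big(L^{-2}\langle[r]_{i\ell},w_{i\ell}\rangle+\sum_x[\rho^2]_{i\ell}(x)\,\Gamma_x(g_n,w_n)\Big)+O\big((H\mathcal E)^{1/2}\big)+\mathsf e.$$
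By the first instance of Lemma 7, the inner sum may be replaced by $-c_j\vartheta L^{-2}\langle[r]_{i\ell},w_{i\ell}\rangle$. The two main terms therefore cancel up to $O(\delta_\ell L^d)$.

Young's inequality and Lemma 8 now yield, for small $\varepsilon$ and large $L$,
$$|\mathbb E_{\mathbb Q}R|+|\mathsf e|\le\tfrac12H+C\mathcal E+C\delta_\ell L^d+C_\ell L^{d-1}\le H+C\delta_\ell L^d+C_\ell L^{d-1}.$$
Combining this with (7), (23) and (24), we obtain
$$\Big|\mathbb E_{\mathbb Q}\Big[M_N-\log\frac{d\mathbb P^*}{d\mathbb P}\Big]-L^d\Lambda(\varphi)\Big|\le H+C\delta_\ell L^d+C_\ell L^{d-1}.\tag{25}$$

If $\mathbb Q=\mathbb P^*$, then $H=0$, and the expectation in (25) is at most $\log\mathbb Ee^{M_N}$ by Jensen's inequality. For the other choice of $\mathbb Q$, that expectation equals $\log\mathbb Ee^{M_N}+H$. The two cases together give
$$\big|L^{-d}\log\mathbb Ee^{M_N}-\Lambda(\varphi)\big|\le C\delta_\ell+C_\ell/L.$$
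Let $N\to\infty$ by bounded convergence, then $L\to\infty$, and finally $\ell\to\infty$. ∎

## Appendix B. The Control Problem

### B.1. Proof of Lemma 2

Let $\mu_k=2\pi^2|k|_D^2$ and $\beta=\frac12\min_{k\ne0}\mu_k$. For $s\ge0$, let $\mathcal X_s$ consist of the real functions $F(t,y)$ whose Fourier coefficients are continuous in $t$ and satisfy
$$\|F\|_{\mathcal X_s}=\sum_k(1+|k|)^s\sup_{t\ge0}e^{\beta t}|\hat F(t,k)|<\infty.$$
This is a Banach algebra. Let $\mathcal X_s^\circ$ be the subspace with vanishing zero mode.

Define two operators by setting their zero modes to zero and, for $k\ne0$,
$$\widehat{I_+F}(t,k)=\int_0^te^{-\mu_k(t-\tau)}\hat F(\tau,k)\,d\tau,\qquad\widehat{I_-F}(t,k)=-\int_t^\infty e^{-\mu_k(\tau-t)}\hat F(\tau,k)\,d\tau.$$
Since $\mu_k-\beta\ge c(1+|k|)^2$, both map $\mathcal X_s$ boundedly into $\mathcal X_{s+2}^\circ$.

Write $\psi^\circ$ and $\varphi^\circ$ for the mean-zero parts of $\psi$ and $\varphi$. The nonzero modes of (6) are equivalent to
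$$\psi^\circ=e^{t\mathcal L}\varphi^\circ+I_+\big(\rho|\nabla\psi^\circ|_\sigma^2\big),\qquad\rho-1=I_-\nabla\cdot(\rho^2\sigma\nabla\psi^\circ).\tag{26}$$
The right sides are continuous polynomial maps of $(\psi^\circ,\rho-1)\in\mathcal X_4^\circ\times\mathcal X_4^\circ$. Their derivative at the origin is strictly triangular, so the identity minus this derivative is invertible.

The implicit function theorem gives a unique small solution of (26). It depends smoothly on $\varphi$ and has norm at most $C\varepsilon$. We recover the mean of $\psi$ from
$$\int\psi(t,\cdot)=\int\varphi+\int_0^t\!\int\rho|\nabla\psi|_\sigma^2 .$$
Equations (6) put the first time derivatives in $\mathcal X_2$. Differentiating once more puts the second time derivatives in $\mathcal X_0$. This proves the stated bounds. The quantities (7) are continuous polynomials in $\varphi$ and the solution, so they are smooth in $\varphi$.

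To first order, $\psi^\circ=e^{t\mathcal L}\varphi^\circ$. The linear term of $\hat\rho(0,k)$ is therefore
$$4\pi^2|k|_\sigma^2\,\hat\varphi(k)\int_0^\infty e^{-2\mu_k\tau}d\tau=S(k)\hat\varphi(k).\qquad∎$$

### B.2. Proof of Lemma 3

The pair $(\rho,\rho\nabla\psi)$ is feasible in (3) for $f_\varphi$, and it achieves the value $\Lambda(\varphi)$. We show that no feasible pair $(\varrho,u)$, for any $f$, does better.

Let $\psi^u$ be the classical solution of
$$\partial_t\psi^u=\mathcal L\psi^u+\sigma u\cdot\nabla\psi^u,\qquad\psi^u(0,\cdot)=\varphi.$$
The maximum principle gives $|\psi^u|\le\varepsilon$. By (3b), $\int\varrho\psi^u=\int\varphi f$ at all times.

Put $w=\psi^u-\psi$, $v=u-\rho\nabla\psi$ and $J=\frac12\int_0^T\!\int|v|_\sigma^2$. Then $|w|\le C\varepsilon$, $w(0,\cdot)=0$, and
$$\partial_tw=\mathcal Lw+\sigma v\cdot\nabla w+\rho\,\sigma\nabla\psi\cdot\nabla w+\sigma v\cdot\nabla\psi.$$
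Multiplying by $w$ and using Young's inequality gives
$$\frac d{dt}\int w^2+c\int|\nabla w|^2\le C\varepsilon\int|v|_\sigma^2+C\varepsilon e^{-2\beta t}\int w^2.$$
By Gronwall's inequality, $\int_0^T\!\int|\nabla w|^2\le C\varepsilon J$, uniformly in $T$.

Equation (6b) gives $\frac d{dt}\int\rho\psi^u=\int\rho\,\sigma v\cdot\nabla\psi^u$. Expanding $|u|_\sigma^2$, we obtain
$$\int(\rho\psi^u)(T,\cdot)-\frac12\int_0^T\!\!\int|u|_\sigma^2=\int\varphi f_\varphi-\frac12\int_0^T\!\!\int\rho^2|\nabla\psi|_\sigma^2+\Big(\int_0^T\!\!\int\rho\,\sigma v\cdot\nabla w-J\Big).$$
The last bracket is at most $(C\sqrt\varepsilon-1)J\le0$. As $T\to\infty$, both $\rho$ and $\varrho$ tend to one uniformly, so the first integral tends to $\int\varphi f$. This proves the lemma. ∎

## Appendix C. Remaining Proofs

### C.1. Proofs of Lemmas 4 and 1

Let $F(f)=\mathbb E\|K_0f\|_2^2$ and $\Gamma(f)=\sum_x\Gamma_x(f)$. Then
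$$F(f)=\|Pf\|_2^2+\Gamma(f)\le\|f\|_2^2,$$
where the inequality is Jensen's. The matrix of $F$ has entries $\sum_x\mathbb E[q_{y-x}q_{y'-x}]\ge0$, row sums one, and diagonal $1-\kappa$. This proves the assertions about $B$.

The variables $\xi_{0,x}(f)$ are independent and centered, so
$$\mathbb EF(K_0f)=F(Pf)+(1-\kappa)\Gamma(f)\le F(f)-\kappa\Gamma(f).$$
It follows that
$$\mathbb EU(K_0f)-U(f)\le\|Pf\|_2^2-\|f\|_2^2=-\frac12\sum_{x,a,b}p_ap_b\big(f(x+a)-f(x+b)\big)^2\le-c\,\mathcal D(f).\tag{27}$$
This proves Lemma 4.

For any $h_0$, Lemma 4 gives $\sum_n\mathbb E\mathcal D(h_n)<\infty$. By (9), $h_n$ converges almost surely to the constant $M_\infty/L^d$. For any deterministic $W_0$, reversing the order of the independent steps gives
$$\langle h_0,W_n\rangle=\langle K_0\cdots K_{n-1}h_0,W_0\rangle\overset{d}{=}\langle h_n,W_0\rangle\longrightarrow M_\infty .$$
Thus $W_n$ has a limit law that does not depend on $W_0$. The chain is Feller on a compact set, so this law is its unique stationary distribution. This proves Lemma 1 and (8). ∎

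### C.2. Proof of Lemma 5

Let $\mathbf 1_z$ be the indicator of site $z$. We have
$$f_j=P^jf_0+\sum_{n<j}\sum_z\xi_{n,z}(f_n)\,P^{j-1-n}\mathbf 1_z.\tag{28}$$
The variables $\xi_{n,z}(f_n)$ are centered and orthogonal. Their variances $a_n=\mathbb E\Gamma_z(f_n)$ do not depend on $z$. Also, $P^jf_0-f_0$ is constant. Hence
$$a_j=|e|_\Xi^2+\sum_{n<j}a_n\gamma_{j-1-n},\qquad\gamma_n=\sum_x\Gamma_x(P^n\mathbf 1_0)=\int\big(\mathbb E|\hat q|^2-|\hat p|^2\big)|\hat p|^{2n}.$$
Since $|\hat p|<1$ almost everywhere, $\sum_n\gamma_n=1-\vartheta$.

Define $c_j=1+\sum_{n<j}c_n\gamma_{j-1-n}$, so that $a_j=c_j|e|_\Xi^2$. By induction, $c_j$ is nondecreasing and at most $1/\vartheta$. Passing to the limit in the recursion shows that its limit is $1/\vartheta$.

Next let $\Phi_x(f)=\frac12\sum_{a,b}p_ap_b(f(x+a)-f(x+b))^2$, which is at least $c\,o_x(f)^2$. By (27) and (28),
$$\mathbb E\Phi_x(f_j)=|e|_D^2+\sum_{n<j}a_n\big(\|P^{j-1-n}\mathbf 1_0\|_2^2-\|P^{j-n}\mathbf 1_0\|_2^2\big)\le|e|_D^2+|e|_\sigma^2.$$

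Finally, (28) gives the third bound with $v_\ell=\sum_{n<\ell}\|P^n\mathbf 1_0\|_2^2$. This is $o(\ell)$ because $\int|\hat p|^{2n}\to0$. ∎

### C.3. Proofs of Theorems 1–3

*Theorem 1.* Combine (8), Theorem 4 and Lemma 3. ∎

*Theorem 2.* When $\Xi$ is nonsingular, $S$ is boundedly invertible on mean-zero functions. By Lemma 2 and the inverse function theorem, every probability density $f$ near $1$ equals $f_\varphi$ for a small mean-zero $\varphi$.

For a trigonometric polynomial $\chi$ and small real $s$, Lemma 3 gives
$$\Lambda(\varphi+s\chi)\ge\Lambda(\varphi)+s\int\chi f .$$
Since $\Lambda$ is smooth, its derivative at $\varphi$ in direction $\chi$ is $\int\chi f$.

Let $\tilde\nu_L$ have density proportional to $\exp\{L^d\int\varphi\,d\pi_L\}$ relative to $\nu_L$. By Theorem 1 and Markov's inequality, for $\delta>0$ and small $s>0$,
$$\limsup_LL^{-d}\log\tilde\nu_L\Big(\int\chi\,d\pi_L>\int\chi f+\delta\Big)\le\Lambda(\varphi+s\chi)-\Lambda(\varphi)-s\int\chi f-s\delta<0.$$
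The same holds for $-\chi$, so $\pi_L\to f\,dy$ in $\tilde\nu_L$-probability.

On a small weak ball around $f\,dy$, the quantity $\int\varphi\,d\pi_L$ is uniformly close to $\int\varphi f$. Changing measure back to $\nu_L$ therefore gives the rate $\int\varphi f-\Lambda(\varphi)$. This equals $V(f)$ by Lemma 3. ∎

*Theorem 3.* The derivative of $\Lambda$ is $f_\varphi=1+S\varphi+O(\|\varphi\|_*^2)$. For mean-zero $\varphi$, integration gives
$$\Lambda(\varphi)=\tfrac12\int\varphi\,S\varphi+O(\|\varphi\|_*^3).$$
Substituting $\varphi=S^{-1}(f-1)+O(\|f-1\|_*^2)$ into $V(f)=\int\varphi f-\Lambda(\varphi)$ proves (5).

For (a), let $\rho=e^{t\mathcal L}f$ and $\psi=\alpha(1-1/\rho)$. Then $\rho^2\sigma\nabla\psi=D\nabla\rho$, and differentiation verifies both equations in (6). The functions $\psi$ and $\rho-1$ are small in $\mathcal X_4$. By uniqueness in (26), $f=f_\varphi$ for $\varphi=\psi(0,\cdot)$. Lemma 3 then gives
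$$V(f)=\frac\alpha2\int_0^\infty\!\!\int|\nabla\log\rho|_D^2=\alpha\int_0^\infty\Big(\frac d{dt}\int\log\rho\Big)dt=-\alpha\int\log f.$$

For (b), the integral $\int F(1+a\cos2\pi k\cdot y)\,dy$ is the same for all integer vectors $k\ne0$. If $V$ had this form, (5) would force $S$ to be constant. Then $D$ and $\sigma$ would be proportional. ∎
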